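\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Cay}{\operatorname{Cay}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}{\langle}
\newcommand{\fr}{\rangle}
\newcommand{\mc}{\mathcal C}
\newcommand{\mk}{\mathcal K}

\begin{document}
\title[Classical groups with a generator of almost linear degree]
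{Babai's diameter bound for classical groups with a generator of almost linear degree}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Babai conjectured that all connected Cayley graphs of non-Abelian finite
simple groups have polylogarithmic diameter. For classical groups of
unbounded rank this is known when one of the generators is a
transvection. We prove it for linear, unitary, symplectic and orthogonal
groups $G$ of dimension $n$, in any characteristic, whenever some
non-identity generator has an eigenspace of codimension at most
$cn/(\log\log|G|)^4$. The proof goes through a criterion which mentions only
commutation: Babai's bound holds as soon as short words exhibit a chain of
centralisers of length $C\log\log|G|$.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ generate a finite group $G$. We write $\Cay(G,X)$ for the undirected
Cayley graph, so $\diam(\Cay(G,X))$ is the least $R$ such that words of length
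at most $R$ in $X\cup X^{-1}$ represent all of $G$. The central problem about
this quantity was stated in \cite{BS}.

\begin{conj}[Babai]\label{conj:babai}
There is a constant $C$ such that $\diam(\Cay(G,X))\leq(\log|G|)^C$ for every
non-Abelian finite simple group $G$ and every generating set $X$ of $G$.
\end{conj}

After Helfgott's work on $\SL(2,p)$ \cite{Helfgott}, groups of Lie type of
bounded rank were settled by Breuillard, Green and Tao \cite{BGT} and by Pyber
and Szab\'o \cite{PS}. Helfgott and Seress \cite{HS} gave a quasipolynomial
bound for alternating groups. For a classical group of dimension $n$ over
$\mathbb F_q$, the general bound recorded in the recent paper \cite{EMST} is
$q^{O(n(\log n)^2)}$, due to Halasi, Mar\'oti, Pyber and Qiao \cite{HMPQ}. For
untwisted groups in large characteristic there is also the bound
$(\log|G|)^{O(n^4)}$ of Bajpai, Dona and Helfgott \cite{BDH}.

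More can be said if $X$ contains an element close to the identity. The
\emph{degree} of a permutation is the size of its support. The degree $\deg g$
of $g\in\PGL(V)$ is the least rank of $\hat g-1$ among the representatives
$\hat g\in\GL(V)$ of $g$, that is, the codimension of a largest eigenspace.
Babai, Beals and Seress \cite{BBS} proved the conjectured bound for generating
sets of $A_n$ with an element of degree at most $0.33n$, and \cite{BGHHSS}
raised this to $0.63n$. With this model in mind, Pyber proposed to attack
Conjecture~\ref{conj:babai} in three steps (see \cite{Eberhard}):
\begin{enumerate}
\item find a short word of degree at most $(1-\epsilon)n$;
\item from this, find a short word of minimal degree;
\item from this, reach every element.
\end{enumerate}
For classical groups, the work on arbitrary generating sets has concerned the
third step. Halasi \cite{Halasi} carried it out for $\SL(n,p)$. Garonzi, Halasi
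and Somlai \cite{GHS} did so for linear, symplectic and unitary groups over
almost all fields of odd order, and Eberhard \cite{Eberhard} removed the
restrictions on the field.

\begin{thm}[Garonzi--Halasi--Somlai, Eberhard]\label{thm:transvection}
If a generating set $X$ of a quasisimple group $G=\SL(V)$, $\mathrm{Sp}(V)$ or
$\mathrm{SU}(V)$ contains a transvection, then
$\diam(\Cay(G,X))\leq(\log|G|)^{O(1)}$.
\end{thm}

These proofs depend on the calculus of maps of rank one and on the
classification of groups generated by transvections. The second step has been
carried out for random generators by Eberhard and Jezernik \cite{EJ}. Our main
result performs the second and third steps together for arbitrary generators,
starting from a degree which is linear in $n$ up to a polylogarithmic factor.

\begin{thm}\label{thm:main}
There are absolute constants $c,C>0$ with the following property. Let $G$ be a
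finite simple linear, unitary, symplectic or orthogonal group whose natural
module has dimension $n$. If a generating set $X$ of $G$ contains an element
$g\neq1$ with
\[
  \deg g\leq\frac{cn}{(\log\log|G|)^4},
\]
then $\diam(\Cay(G,X))\leq(\log|G|)^C$.
\end{thm}

Nothing is assumed about the order or the Jordan form of $g$, or about the
characteristic. Since $\log|G|=O(n^2\log q)$, we obtain the following by
applying the theorem to a ball in $\Cay(G,X)$.

\begin{cor}\label{cor:main}
Fix $a>0$, and let $G$ be as above, defined over $\mathbb F_q$, with
$\log q\leq n^a$ and with $n$ large in terms of $a$. If some word of length at
most $R$ in a generating set $X$ represents an element $g\neq 1$ with
$\deg g\leq n/(\log n)^5$, then $\diam(\Cay(G,X))\leq R(\log|G|)^C$.
\end{cor}

So for these groups Babai's conjecture is equivalent to the existence of a
single short non-trivial word with an eigenspace of codimension at most
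$n/(\log n)^5$.

\begin{rem}
We do not prove Conjecture~\ref{conj:babai}, and we miss the linear range in
Pyber's second step by the factor $(\log\log|G|)^4$. Moreover,
Theorem~\ref{thm:main} is vacuous when $\log\log q$ exceeds about $n^{1/4}$,
whereas Theorem~\ref{thm:transvection} holds for all $q$.
\end{rem}

We deduce Theorem~\ref{thm:main} from a criterion in which the degree does not
appear.

\begin{defin}
A \emph{ladder of length $L$} in a group consists of elements
$y_1,\ldots,y_L$, $z_1,\ldots,z_L$ such that each $z_j$ commutes with
$y_1,\ldots,y_{j-1}$ but not with $y_j$.
\end{defin}

\begin{thm}\label{thm:ladder}
There is an absolute constant $C$ with the following property. Let $G$ be a
finite simple classical group of dimension $n\geq9$. If a generating set $X$ of
$G$ contains a ladder of length at least $C\log\log|G|$, then
$\diam(\Cay(G,X))\leq(\log|G|)^C$.
\end{thm}

The argument has three parts.
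\begin{itemize}
\item An element of small degree has few short conjugates, so the pigeonhole
principle produces a ladder of short words.
\item A long ladder cannot be represented in small dimension by unitary matrices
whose commutators are all far from $1$. Hence any approximate unitary
representation of dimension $(\log|G|)^{O(1)}$ sends some short non-trivial
word very close to $1$.
\item If the spectral gap is tiny, the heat kernel yields such a representation.
Using the word just found, we can double the jump rate of the random walk along
a suitable generating set while hardly changing the gap. Doing this
$O(\log|G|)$ times gives a contradiction.
\end{itemize}

Several ideas are borrowed. Bounding conjugacy classes in order to find
centralising elements is due to Helfgott \cite{Helfgott}, in the spirit of
Larsen and Pink \cite{LP}. Shrinking commutators of unitary matrices goes back to
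the proofs of Jordan's theorem by Bieberbach and Frobenius, and the use of a
conjugate with small but non-zero overlap comes from \cite{BBS}. The entropy
argument in Lemma~\ref{lem:entropy} is patterned on Nayak's bound for random
access codes \cite{Nayak}. Lemma~\ref{lem:heat} adapts the entropy estimate in
Ozawa's proof of Gromov's theorem \cite{Ozawa} and Gleason's commutator lemma
(see \cite{Tao}). We use neither the product theorem nor
Theorem~\ref{thm:transvection}. The only substantial input from finite group
theory is Theorem~\ref{thm:LS} below.

\section{Preliminaries}

Throughout, $G\leq\PGL(V)$ is a finite simple classical group and $V$ is its
natural module, of dimension $n\geq9$. As usual, orthogonal groups of odd
dimension are taken in odd characteristic, so $V$ and $V^*$ are irreducible.
The hypothesis of Theorem~\ref{thm:main} forces $n\geq 9$ if $c$ is small.

Put $N=\lceil\log_2|G|\rceil$, so that $n\leq N$. \emph{We always assume that
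$N$ exceeds a suitable absolute constant}; the finitely many remaining groups
only affect the value of $C$. Logarithms without a base are natural. We write
$g^x=x^{-1}gx$ and $[a,b]=a^{-1}b^{-1}ab$. For the generating set under
discussion, $B(R)$ is the set of elements of length at most $R$.

\subsection{Elements of small degree}
If $\deg g<n/2$, then $g$ has exactly one representative $\hat g$ with
$\rk(\hat g-1)<n/2$. In this case let $U(g)=\im(\hat g-1)\leq V$, and let
$U^*(g)\leq V^*$ be the annihilator of $\ker(\hat g-1)$. Both have dimension
$\deg g$, and both are moved in the natural way when $g$ is conjugated. We have
$U(g^{-1})=U(g)$. If $\sum_i\deg g_i<n/2$, then $\hat g_1\cdots\hat g_k$ is the
distinguished representative of $g_1\cdots g_k$, and
\begin{equation}\label{eq:support}
  U(g_1\cdots g_k)\leq U(g_1)+\dots+U(g_k).
\end{equation}

\subsection{Short conjugates which do not commute}
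The first lemma is standard (compare \cite[Lemma~2.1]{GHS}).

\begin{lem}\label{lem:normal}
If $1\neq g\in G$, then $\{g^x\,|\,x\in B(N)\}$ generates $G$. In particular,
for any $h\neq1$ there is an $x\in B(N)$ with $[g^x,h]\neq1$.
\end{lem}
\begin{proof}
The subgroups $H_i=\fl g^x\,|\,x\in B(i)\fr$ increase, so $H_i=H_{i+1}$ for some
$i<N$. Then $H_i$ is normalised by the generators, and hence equals $G$.
\end{proof}

We need a version with several elements $h$ at once. It rests on the following
special case of the main theorem of Liebeck and Saxl \cite{LS}, whose
exceptions do not occur for $n\geq 9$.

\begin{thm}[Liebeck--Saxl]\label{thm:LS}
Let $G$ be a simple classical group of dimension at least $9$ over
$\mathbb F_q$. In any faithful primitive action of $G$, the proportion of points
fixed by a non-identity element is at most $4/(3q)\leq2/3$.
\end{thm}

The bound extends to all non-trivial transitive actions, since passing to a
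system of blocks cannot decrease the proportion of fixed points.

\begin{lem}\label{lem:escape}
Let $g,a_1,\ldots,a_M$ be non-identity elements of $G$. There is an
$x\in B(n^{4M})$ such that $[g^x,a_i]\neq1$ for at least $M/3$ indices $i$.
\end{lem}
\begin{proof}
Apply Theorem~\ref{thm:LS} to the conjugation action on the class of $g$. By
averaging, there are $x_0\in G$ and a set $I$ of at least $M/3$ indices with
$[g^{x_0},a_i]\neq1$ for all $i\in I$.

It remains to make $x_0$ short, by the usual escape argument. Let $\tau$ be the
faithful representation of $G$ on $\End(V)$ by conjugation. For $i\in I$ choose
an entry $f_i(x)$ of the matrix $\tau(g^x)\tau(a_i)-\tau(a_i)\tau(g^x)$ with
$f_i(x_0)\neq0$. Each $f_i$ is a matrix coefficient of a representation of
dimension $n^4$. Thus $f=\prod_{i\in I}f_i$ has the form
$f(x)=\phi(\theta(x)u)$, where $\theta$ is a representation of dimension at most
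$n^{4M}$, $u$ is a vector and $\phi$ is a linear form. The spans of the sets
$\theta(B(j))u$ increase strictly until they become invariant. So
$\theta(B(n^{4M}))u$ has the same span as $\theta(G)u$. As $f(x_0)\neq0$, the
function $f$ does not vanish identically on $B(n^{4M})$.
\end{proof}

\subsection{Subspaces in general position}
Short words move subspaces into almost general position. The proof is a version
of the Harder--Narasimhan argument.

\begin{lem}\label{lem:general}
There is an $r\leq N^5$ such that, for $\sigma$ uniformly distributed in $B(r)$
and for any two subspaces $U,W$ of $V$, or of $V^*$,
\[
  \mathbb E\dim(\sigma U\cap W)\leq\frac{2\dim U\dim W}{n}.
\]
\end{lem}
\begin{proof}
Since $(1+n^{-4})^{Nn^4}\geq2^N\geq|G|$, there is an $r\leq Nn^4$ with
$|B(r+1)|\leq(1+n^{-4})|B(r)|$. We treat $V$; the proof for $V^*$ is the same.
Fix $U$ and put
\[
  f(W)=\mathbb E\dim(\sigma U\cap W)-\frac{\dim U\dim W}{n}.
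\]
Then $f(0)=f(V)=0$ and $f(W+W')+f(W\cap W')\geq f(W)+f(W')$. By the choice of
$r$, applying a generator to $W$ changes $f(W)$ by at most $n^{-3}$.

It suffices to show that $f\leq1/n$. Let $W$ maximise $f$; we may assume
$W\neq0$. By irreducibility, there are $x_1,\ldots,x_k\in B(n)$ with $k\leq n$
and $W+x_1W+\dots+x_kW=V$. For $W_i=W+x_1W+\dots+x_iW$ we have
\[
  f(W_i)\geq f(W_{i-1})+f(x_iW)-f(W_{i-1}\cap x_iW)\geq f(W_{i-1})-n^{-2}.
\]
Hence $0=f(V)\geq f(W)-1/n$.
\end{proof}

\section{Finding short words close to the identity in a unitary group}
\label{sec:unitary}

For the rest of the paper we fix
\[
  \eps=10^{-7},\qquad L=\lceil5\eps^{-4}\log N\rceil .
\]
As $N$ is large, $L\leq N$. In this section $S$ is a generating set of $G$ with
$|S|\leq6N$ which contains a ladder $y_1,\ldots,y_L,z_1,\ldots,z_L$, and $F$ is
the free group on the set $S$. We write $|g|$ for the length of a word $g\in F$,
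and we call $g$ \emph{essential} if its image in $G$ is not $1$. The operator,
Hilbert--Schmidt and trace norms are denoted by $\|\cdot\|$, $\|\cdot\|_2$ and
$\|\cdot\|_1$. Our goal is the following.

\begin{prop}\label{prop:kernel}
There is an absolute constant $C_1$ with the following property. Let $r$ be a
unitary representation of $F$ on a space $W$ with $1\leq\dim W\leq N^5$, such
that
\begin{equation}\label{eq:relations}
  \|r(y_i)r(z_j)-r(z_j)r(y_i)\|\leq N^{-2}\qquad(i<j).
\end{equation}
Then some essential word $f$ with $|f|\leq N^{C_1}$ satisfies
$\|r(f)-1\|\leq N^{-3}$.
\end{prop}

Fix such an $r$. Until the end of the section we write $g$ for the matrix
$r(g)$. The space $\End(W)$ carries the inner product $\fl A,B\fr=\tr(AB^*)$,
and $F$ acts on it unitarily by $\Ad(x)B=xBx^{-1}$.

\subsection{Commutators along a ladder}
For a density operator $\sigma$, that is, a positive semidefinite operator of
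trace $1$, let $\mathsf H(\sigma)=-\tr(\sigma\log\sigma)$. The quantum Pinsker
inequality (see \cite[Chapter~5]{Watrous}) states that
$\tr(\sigma(\log\sigma-\log\tau))\geq\frac12\|\sigma-\tau\|_1^2$ for density
operators $\sigma,\tau$. Applying it to $\sigma$ and to $\sigma'$, with
$\tau=(\sigma+\sigma')/2$, gives
\begin{equation}\label{eq:pinsker}
  \mathsf H\Big(\frac{\sigma+\sigma'}2\Big)
  -\frac{\mathsf H(\sigma)+\mathsf H(\sigma')}2\geq\frac18\|\sigma-\sigma'\|_1^2 .
\end{equation}

\begin{lem}\label{lem:entropy}
Let $Z\in\End(W)$ satisfy $\|Z\|_2\leq1$, and $\|uZ-Zu\|_2\leq\eps$ for all words
$u$ with $|u|\leq L$. Then $\|([y_j,z_j]-1)Z\|_2\leq8\eps$ for some $j$.
\end{lem}
\begin{proof}
We may assume $Z\neq0$. Let $u_j=y_j^{e_j}\cdots y_1^{e_1}$, where the $e_i$ are
independent and uniform in $\{0,1\}$, and let $u_0=1$. Let $\sigma_j$ be the
expectation of the orthogonal projection of $\End(W)$ onto the line spanned by
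$u_jZ$. This is a density operator on a space of dimension at most $N^{10}$.
Thus $\mathsf H(\sigma_0)=0$ and $\mathsf H(\sigma_L)\leq10\log N$, and we can
choose $j$ with
\[
  \mathsf H(\sigma_j)-\mathsf H(\sigma_{j-1})\leq\frac{10\log N}{L}\leq2\eps^4 .
\]
Write $y=y_j$, $z=z_j$, $u=u_{j-1}$ and $\sigma=\sigma_{j-1}$. We have
$\sigma_j=(\sigma+\sigma')/2$, where $\sigma'$ is the conjugate of $\sigma$ under
left multiplication by $y$. As $\mathsf H(\sigma')=\mathsf H(\sigma)$,
inequality \eqref{eq:pinsker} gives $\|\sigma-\sigma'\|_1\leq4\eps^2$.

By \eqref{eq:relations} we have $\|zu-uz\|\leq LN^{-2}\leq\eps$, so
\begin{equation}\label{eq:commutes}
  \|zuZ-uZz\|_2\leq2\eps
\end{equation}
for every value of $u$. The operator $T=(\Ad(z)-1)^*(\Ad(z)-1)$ satisfies
$\|T-2\|\leq2$. Therefore
\begin{align*}
  \mathbb E\|zyuZ-yuZz\|_2^2
  &=\|Z\|_2^2\tr(\sigma'T)
   \leq\|Z\|_2^2\tr(\sigma T)+2\|\sigma-\sigma'\|_1\\
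  &\leq\mathbb E\|zuZ-uZz\|_2^2+8\eps^2\leq12\eps^2 .
\end{align*}
Fix a value of $u$ with $\|zyuZ-yuZz\|_2\leq4\eps$. Together with
\eqref{eq:commutes} this gives $\|(zy-yz)uZ\|_2\leq6\eps$. Finally,
\[
  \|([y,z]-1)Z\|_2=\|(zy-yz)Zu\|_2\leq6\eps+2\|uZ-Zu\|_2\leq8\eps. \qedhere
\]
\end{proof}

\subsection{Halving the distance to the identity}
For a word $g$ put
\[
  A_g=(g-1)^*(g-1)=2-g-g^{-1},\qquad D(g)=\tr A_g=\|g-1\|_2^2 .
\]
Then $0\leq A_g\leq4$, so $\|A_g\|_2^2\leq4D(g)$. Also $A_{g^{-1}}=A_g$, and the
triangle inequality gives $A_{gh}\leq2(A_g+A_h)$. Since
$gh-hg=(g-1)(h-1)-(h-1)(g-1)$, and both products have squared Hilbert--Schmidt
norm $\fl A_g,A_h\fr$, we have
\begin{equation}\label{eq:overlap}
  D([g,h])\leq4\fl A_g,A_h\fr .
\end{equation}

\begin{lem}\label{lem:halving}
There is an absolute constant $K$ such that, for every essential word $g$, there
is an essential word $g_2$ with $D(g_2)\leq D(g)/2$ and $|g_2|\leq K(|g|+N^K)$.
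\end{lem}
\begin{proof}
Put $b=2D(g)^{1/2}$, so that $\|A_g\|_2\leq b$. We may assume $b>0$.

\medskip
\noindent\textbf{Step 1: An averaging operator.}
Consider the following operators on $\End(W)$:
\[
  Q=\frac12+\frac1{4|S|}\sum_{s\in S}\big(\Ad(s)+\Ad(s^{-1})\big),\qquad
  Q_g=\frac12+\frac14\big(\Ad(g)+\Ad(g^{-1})\big),
\]
\[
  \Phi=Q^{N^4},\qquad \Psi=\Phi Q_g\Phi,\qquad E=\Phi\Psi^t\Phi,
  \qquad\text{where }t=\lceil2\eps^{-2}\rceil .
\]
All of them are self-adjoint with spectrum in $[0,1]$. Moreover, $E$ is the
expectation of $\Ad(x)$ for a random word $x$ with
$|x|\leq t|g|+(2t+2)N^4$. In particular, $E$ maps positive semidefinite matrices
to positive semidefinite matrices. We claim that
\begin{equation}\label{eq:invariant}
  \|(\Ad(u)-1)E\|\leq\eps\quad\text{and}\quad\|E(\Ad(u)-1)\|\leq\eps
\end{equation}
whenever $|u|\leq3N$ or $u=g^{\pm1}$. By taking adjoints, it is enough to prove
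the first inequality. We use that $(1-a)a^{2m}\leq1/(2m)$ for $a\in[0,1]$. For
$s\in S$ and $B\in\End(W)$,
\[
  \|(\Ad(s)-1)\Phi B\|_2^2\leq4|S|\fl(1-Q)\Phi B,\Phi B\fr\leq12N^{-3}\|B\|_2^2 .
\]
This settles the case $|u|\leq3N$, since $3N\sqrt{12}\,N^{-3/2}\leq\eps$. Next,
with $B'=\Psi^t\Phi B$,
\[
  \|(\Ad(g)-1)EB\|_2^2=4\fl(\Phi^2-\Psi)B',B'\fr
  \leq4\fl(1-\Psi)B',B'\fr\leq\frac2t\|B\|_2^2 ,
\]
which settles the case $u=g^{\pm1}$.

\medskip
\noindent\textbf{Step 2: A word whose conjugates spread out.}
Let $Z=EA_g$. Then $\|Z\|_2\leq b$, and $\|uZ-Zu\|_2\leq\eps b$ for all $u$ as in
\eqref{eq:invariant}. Put $m(h)=\|(h-1)Z\|_2$. This function is subadditive,
$m(h^{-1})=m(h)$, and for such $u$ we have
\[
  m(h^u)=\|(h-1)uZ\|_2\leq m(h)+2\eps b .
\]
Lemma~\ref{lem:entropy}, applied to $Z/b$, gives a $j$ with
$m([y_j,z_j])\leq8\eps b$. The word $[y_j,z_j]$ is essential. By
Lemma~\ref{lem:normal} it has a conjugate $c$, by a word of length at most $N$,
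such that $g_1=[g,c]$ is essential. Note that $|c|\leq3N$ and
$m(c)\leq10\eps b$.

From $g_1=(c^{-1})^gc$ we get $m(g_1)\leq22\eps b$. From $g_1=g^{-1}g^c$ we get
\[
  A_{g_1}\leq2(A_g+A_{g^c}),\qquad D(g_1)\leq b^2,\qquad\|A_{g_1}\|_2\leq2b .
\]
By \eqref{eq:invariant} we have $\|EA_{g^c}-Z\|_2\leq\eps b$. By the
Cauchy--Schwarz inequality,
$\fl Z,A_{g_1}\fr\leq\|g_1-1\|_2\,m(g_1)\leq22\eps b^2$. As $E^2\leq E$, and as
positive semidefinite matrices have non-negative inner product,
\begin{align*}
  \|EA_{g_1}\|_2^2&\leq\fl EA_{g_1},A_{g_1}\fr
  \leq2\fl EA_g+EA_{g^c},A_{g_1}\fr\\
  &\leq4\fl Z,A_{g_1}\fr+4\eps b^2\leq92\eps b^2 .
\end{align*}

\medskip
\noindent\textbf{Step 3: A small essential commutator.}
Let $M=1/\eps$. Take independent copies $x_1,\ldots,x_M$ of the random word from
Step~1, and put $a_i=x_ig_1x_i^{-1}$ and $\bar A=\frac1M\sum_iA_{a_i}$. Then
\[
  \mathbb E\|\bar A\|_2^2\leq\|EA_{g_1}\|_2^2+\frac{\|A_{g_1}\|_2^2}M\leq96\eps b^2 ,
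\]
so we can fix the $x_i$ in such a way that $\|\bar A\|_2\leq10\sqrt\eps\,b$. By
Lemma~\ref{lem:escape}, there is a conjugate $h$ of $g_1$, by a word of length at
most $N^{4M}$, such that $[h,a_i]$ is essential for at least $M/3$ indices $i$.
The numbers $\fl A_h,A_{a_i}\fr$ are non-negative, and their average is
$\fl A_h,\bar A\fr\leq20\sqrt\eps\,b^2$. Hence one of these essential
commutators $g_2=[h,a_i]$ has $\fl A_h,A_{a_i}\fr\leq60\sqrt\eps\,b^2$. By
\eqref{eq:overlap},
\[
  D(g_2)\leq240\sqrt\eps\,b^2=960\sqrt\eps\,D(g)\leq D(g)/2 .
\]
The bound on $|g_2|$ holds because $t$ and $M$ are absolute constants.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kernel}]
The word $y_1$ is essential and $D(y_1)\leq4N^5$. After $O(\log N)$ applications
of Lemma~\ref{lem:halving} we reach an essential word $f$ with
$D(f)\leq N^{-6}$. Its length is at most $(2K)^{O(\log N)}N^K=N^{O(1)}$.
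\end{proof}

\section{The proof of the main theorem}

We first use an element of small degree to construct a ladder, which reduces
Theorem~\ref{thm:main} to Theorem~\ref{thm:ladder}. We then prove
Theorem~\ref{thm:ladder}.

\subsection{Counting elements of small degree}
Unless the degree can be halved cheaply, there are few short elements of small
degree compared with the size of a somewhat larger ball.

\begin{prop}\label{prop:count}
Let $k\geq2$, $R\geq N^5$ and $1\leq d\leq n/(12k^3)$ be integers. Assume that
every non-identity element of $B(6R)$ has degree larger than $d/2$. Then the set
$\mc=\{g\in B(R)\,|\,\deg g\leq d\}$ satisfies
\[
  |\mc|^k\leq2|B(5kR)|^2 .
\]
\end{prop}
\begin{proof}
Put $e=2k^2d^2/n$. Since $2kd<n/2$, we may apply \eqref{eq:support} to products
of up to $2k$ elements of degree at most $d$. For a subspace $W\leq V$ with
$\dim W\leq kd$, let
\[
  \mk(W)=\{g\in B(3R)\,|\,\deg g\leq d,\ \dim((U(g)+W)/W)\leq e\}.
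\]
We first show that
\begin{equation}\label{eq:local}
  |\mk(W)|^k\leq|B(5kR)| .
\end{equation}
Using Lemma~\ref{lem:general}, choose $\tau_k,\tau_{k-1},\ldots,\tau_1\in B(R)$
in this order so that
\[
  \dim\Big(\tau_iW\cap\sum_{l>i}\tau_lW\Big)\leq\frac{2k^3d^2}n\qquad
  \text{for all }i .
\]
To $(g_1,\ldots,g_k)\in\mk(W)^k$ assign the element $a_1\cdots a_k\in B(5kR)$,
where $a_l=\tau_lg_l\tau_l^{-1}$. Suppose that a different tuple $(g_l')$ gives
the same product $a_1'\cdots a_k'$, and let $i$ be the first index with
$g_i\neq g_i'$. Then
\[
  1\neq h=(a_i')^{-1}a_i=a_{i+1}'\cdots a_k'(a_{i+1}\cdots a_k)^{-1}.
\]
By the first expression, $U(h)\leq\tau_iW+E_1$ with $\dim E_1\leq2e$. By the
second, $U(h)\leq\sum_{l>i}\tau_lW+E_2$ with $\dim E_2\leq2(k-1)e$. Hence
\[
  \deg h\leq\frac{2k^3d^2}n+2ke=\frac{6k^3d^2}n\leq\frac d2 .
\]
But $h$ is conjugate to $(g_i')^{-1}g_i\in B(6R)$, contrary to our assumption.
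So the assignment is injective, which proves \eqref{eq:local}.

Now let $(c_1,\ldots,c_k)\in\mc^k$. Take independent random elements
$\sigma_1,\ldots,\sigma_k$ as in Lemma~\ref{lem:general}, and put
$g_i=\sigma_ic_i\sigma_i^{-1}\in B(3R)$. The defect
\[
  \delta=\sum_i\dim U^*(g_i)-\dim\sum_iU^*(g_i)
  =\sum_i\dim\Big(U^*(g_i)\cap\sum_{l<i}U^*(g_l)\Big)
\]
has expectation at most $k^2d^2/n=e/2$. By Markov's inequality, we can fix the
$\sigma_i$ so that $\delta\leq e$ for at least half of the tuples in $\mc^k$.

For such a tuple let $z=g_1\cdots g_k\in B(3kR)$. The map $\hat z-1$ is the
composite of
\[
  \psi\colon V\to\bigoplus_iU(g_i),\qquad
  \psi(v)=\big((\hat g_i-1)\hat g_{i+1}\cdots\hat g_kv\big)_{i=1}^k ,
\]
and the addition map onto $\sum_iU(g_i)$. Reading the coordinates from the last
one to the first, we see that $\ker\psi=\bigcap_i\ker(\hat g_i-1)$. So the image
of $\psi$ has codimension $\delta$, and $U(z)$ has codimension at most $e$ in
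$\sum_iU(g_i)$. It follows that every $g_i$ lies in $\mk(U(z))$. By
\eqref{eq:local}, each value of $z$ arises from at most $|B(5kR)|$ such tuples.
Thus $|\mc|^k/2\leq|B(3kR)|\cdot|B(5kR)|$.
\end{proof}

\subsection{Generating a ladder}

\begin{prop}\label{prop:ladder}
Let $k=\lceil(3L)^{10/9}\rceil$. If the generating set contains an element
$g\neq1$ with $\deg g\leq n/(12k^3)$, then $B(2N^{30})$ contains a ladder of
length $L$.
\end{prop}
\begin{proof}
Write $\gamma(R)=\log_2|B(R)|$, so that $1\leq\gamma(R)\leq N$ for $R\geq1$.
Starting with $R=N^5$ and the given $g$, we perform the following moves for as
long as one of them is possible.
\begin{enumerate}
\item If $B(24R)$ contains a non-identity element of degree at most
$(\deg g)/2$, replace $g$ by this element and $R$ by $24R$.
\item If $\gamma(20kR)>k^{1/10}\gamma(R)$, replace $R$ by $20kR$.
\end{enumerate}
There are at most $\log_2N$ moves of the first kind, and together they multiply
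$R$ by at most $N^5$. There are at most $10\log N/\log k$ moves of the second
kind. As $k\geq20$, together they multiply $R$ by at most $N^{20}$. So the
process stops with $R\leq N^{30}$ and $1\neq g\in B(R)$.

Let $\mc=\{g^x\,|\,x\in B(R+N)\}\subseteq B(4R)$. We apply
Proposition~\ref{prop:count} with $d=\deg g$ and with $4R$ in place of $R$. Since
neither move is possible, we get
\[
  \log_2|\mc|\leq\frac3k\gamma(20kR)\leq3k^{-9/10}\gamma(R)\leq\frac{\gamma(R)}L .
\]
In particular, $|\mc|^{L-1}<|B(R)|$.

Let $j\leq L$, and suppose that $y_1,\ldots,y_{j-1}$ have been chosen in
$\{g^x\,|\,x\in B(N)\}$. The map $u\mapsto(y_1^u,\ldots,y_{j-1}^u)$ from $B(R)$
to $\mc^{j-1}$ is not injective. If $u\neq u'$ have the same image, then
$z_j=u'u^{-1}$ is a non-identity element of $B(2R)$ which commutes with
$y_1,\ldots,y_{j-1}$. Lemma~\ref{lem:normal} provides $y_j=g^x$, with
$x\in B(N)$, which does not commute with $z_j$. This constructs a ladder in
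$B(2R)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $12k^3=O((\log\log|G|)^4)$, so Proposition~\ref{prop:ladder} applies if
$c$ is small enough. We prove below that a ladder of length $L$ suffices for the
conclusion of Theorem~\ref{thm:ladder}. Applying this to the generating set
$B(2N^{30})$ gives $\diam(\Cay(G,X))\leq N^{O(1)}$.
\end{proof}

\subsection{Two length functions defined by a heat kernel}
Let $G$ act on the complex space $\ell^2(G)$ by left translations, and let
$\ell^2_0(G)$ be the orthogonal complement of the constants. A \emph{weight} is a
function $w\colon G\to[0,\infty)$ with $w(g)=w(g^{-1})$. Its Laplacian is
$\Delta_w=\sum_gw(g)(1-g)$, so that
\[
  \fl\Delta_wv,v\fr=\frac12\sum_gw(g)\|gv-v\|^2 .
\]
Let $\lambda(w)$ be the least eigenvalue of $\Delta_w$ on $\ell^2_0(G)$.

Suppose that the support of $w$ generates $G$. Let $p_t=e^{-t\Delta_w}\delta_1$,
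where $\delta_1$ is the point mass at the identity. This is a positive
probability vector for $t>0$, and $\sum_xp_t(x)x=e^{-t\Delta_w}$. Put $p=p_1$,
and choose a unit eigenvector $v\in\ell^2_0(G)$ for $\lambda(w)$. We define an
operator $J$ on $\ell^2(G)$ and two functions on $G$ by
\[
  J\xi=\sum_x\xi(x)\sqrt{p(x)}\,xv,\qquad
  \alpha(g)=\|g\sqrt p-\sqrt p\|,\qquad\beta(g)=\|(g-1)J\| .
\]
Clearly $\|J\|\leq\|J\|_2=1$. Both $\alpha$ and $\beta$ are subadditive and
invariant under inversion. The function $\alpha$ does not depend on $v$, and it
depends continuously on $w$.

\begin{lem}\label{lem:heat}
With this notation, the following hold for all $a,b,g,h\in G$.
\begin{enumerate}
\item $\sum_{x\in G}w(x)\alpha(x)^2\leq N/2$.
\item $\|gJg^{-1}-J\|_2=\alpha(g)$ and $\beta(h^g)\leq\beta(h)+2\alpha(g)$.
\item If $\lambda(w)\leq1$, then
$\|(a-1)(b-1)v\|\leq6\alpha(b)(\beta(a)+\alpha(b))$.
\end{enumerate}
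\end{lem}
\begin{proof}
(1) Let $H(t)$ be the Shannon entropy of $p_t$, and let
$\alpha_t(g)=\|g\sqrt{p_t}-\sqrt{p_t}\|$. For positive reals we have
$(x-y)(\log x-\log y)\geq4(\sqrt x-\sqrt y)^2$. Hence
\[
  H'(t)=\frac12\sum_gw(g)\fl gp_t-p_t,\log(gp_t)-\log p_t\fr
  \geq2\sum_gw(g)\alpha_t(g)^2 .
\]
For $t<1$, the pair $(gp,p)$ is obtained from $(gp_t,p_t)$ by right convolution
with $p_{1-t}$. Markov operators do not increase the Hellinger distance, so
$\alpha_t(g)\geq\alpha(g)$. Now integrate over $0<t<1$ and use
$H(1)\leq\log|G|\leq N$.

(2) We have $gJg^{-1}\xi=\sum_x\xi(x)(g\sqrt p)(x)\,xv$, which gives the first
claim. The second follows from $\beta(h^g)=\|(h-1)gJg^{-1}\|$.

(3) Put $\xi=b\sqrt p-\sqrt p$, so that $\|\xi\|=\alpha(b)$ and
$bp-p=\xi\cdot(\sqrt p+b\sqrt p)$ pointwise. Since
$v=e^{\lambda(w)}\sum_xp(x)xv$, we get
\[
  (b-1)v=e^{\lambda(w)}\sum_x(bp-p)(x)\,xv
  =e^{\lambda(w)}\big(J\xi+bJb^{-1}\xi\big).
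\]
Therefore $\|(a-1)(b-1)v\|\leq3\alpha(b)(\beta(a)+\beta(a^b))$, and (2) finishes
the proof.
\end{proof}

From now on, $S$ is a symmetric generating set of $G$ with $1\notin S$ and
$|S|\leq6N$, which contains a ladder of length $L$. Balls are taken with respect
to $S$. We put
\[
  \ell=\lceil N^{C_1}\rceil,\qquad\eta=N^{-2},\qquad
  \gamma_0=\ell^{-1}N^{-13},\qquad w_0=N\gamma_0^{-2},
\]
where $C_1$ is the constant of Proposition~\ref{prop:kernel}.

\begin{lem}\label{lem:beta}
If $\alpha(s)\leq\gamma_0$ for all $s\in S$, then there is an $f\in B(\ell)$
with $f\neq1$ and $\beta(f)\leq\eta$.
\end{lem}
\begin{proof}
The operator $\rho=JJ^*$ is positive semidefinite of trace $1$. By
Lemma~\ref{lem:heat}(2), we have $\|s\rho-\rho s\|_2\leq2\gamma_0$ for $s\in S$.
At most $32\eta^{-2}$ eigenvalues of $\rho$ are $\geq\eta^2/32$. So
$[\eta^2/32,\eta^2/16]$ contains an open interval of length $\eta^4/2048$ which
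is free of eigenvalues. Let $P$ be the spectral projection of $\rho$ for the
eigenvalues above this interval, and let $W$ be its image. Then
\[
  \dim W\leq32N^4\leq N^5,\qquad\|(1-P)J\|\leq\eta/4 .
\]
If $W=0$, then any $f\in S$ will do, so assume $W\neq0$.

In an eigenbasis of $\rho$, the entries of $s\rho-\rho s$ are those of $s$
multiplied by differences of eigenvalues. Hence
\[
  \|(1-P)sP\|\leq4096\eta^{-4}\gamma_0\leq\delta,\qquad
  \text{where }\delta=\ell^{-1}N^{-4}.
\]
The singular values of $PsP$ on $W$ therefore lie in $[1-\delta,1]$. Let $r(s)$
be the unitary factor in the polar decomposition of this operator on $W$. Then
$\|(s-r(s))|_W\|\leq2\delta$, and the same bound follows for $s^{-1}$ and
$r(s)^{-1}$. Extend $r$ to a unitary representation of the free group on $S$. By
induction on the length, a word $u$ with image $\bar u\in G$ satisfies
\[
  \|(\bar u-r(u))|_W\|\leq2\delta|u| .
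\]
In particular, \eqref{eq:relations} holds, since $8\delta\leq N^{-2}$. Let
$f\in B(\ell)$ be the image in $G$ of the essential word provided by
Proposition~\ref{prop:kernel}. Then $f\neq1$ and
\[
  \beta(f)\leq\|(f-1)P\|+2\|(1-P)J\|\leq N^{-3}+2\delta\ell+\eta/2\leq\eta. \qedhere
\]
\end{proof}

\subsection{Doubling a weight}
For $1\neq h\in G$, let $\Sigma(h,R)$ consist of the elements $h^x$ with
$x\in B(R)$ and their inverses. We write $1_S$ for the indicator function of $S$,
and we consider the following property.
\begin{quote}
$\mathrm P(h,R,\omega,\theta)$: every symmetric probability measure $\nu$ on
$\Sigma(h,R)$ satisfies $\lambda(w_01_S+\omega\nu)\leq\theta$.
\end{quote}
The length of $h$ plays no role here. This is what allows us to repeat the next
step $O(N)$ times.

\begin{lem}\label{lem:doubling}
Assume $\mathrm P(h,R,\omega,\theta)$, where $\ell+3N\leq R\leq\ell N^3$,
$\omega\geq w_0$ and $\theta\leq1$. Then there is an $h_2\neq1$ for which
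\[
  \mathrm P\Big(h_2,\ R-\ell-3N,\ 2\omega,\ \theta+\frac1{10N}\Big)
\]
holds.
\end{lem}
\begin{proof}
Put $\Sigma=\Sigma(h,R)$ and $\gamma_1=(N/\omega)^{1/2}\leq\gamma_0$. We first
choose $\nu$ so that $\alpha$ is small on the whole of $\Sigma$, by the device of
Nash \cite{Nash}. For a symmetric probability measure $\nu$ on $\Sigma$, let
$\alpha_\nu$ be the function $\alpha$ of the weight $w_01_S+\omega\nu$, and put
\[
  \phi_\nu(\sigma)=\max\{0,\alpha_\nu(\sigma)^2-\gamma_1^2\},\qquad
  T_\nu=\sum_{\sigma\in\Sigma}\phi_\nu(\sigma).
\]
The map $\nu\mapsto(\nu+\phi_\nu)/(1+T_\nu)$ sends the compact convex set of
these measures continuously into itself. By Brouwer's theorem it has a fixed
point $\nu$, and then $T_\nu\nu=\phi_\nu$. If $T_\nu>0$, then
$\alpha_\nu>\gamma_1$ on the support of $\nu$, which contradicts
Lemma~\ref{lem:heat}(1). So $T_\nu=0$.

Fix this $\nu$, and let $v,\alpha,\beta$ belong to the weight
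$w_01_S+\omega\nu$. We have just shown that $\alpha\leq\gamma_1$ on $\Sigma$.
Also $\alpha\leq\gamma_0$ on $S$, by Lemma~\ref{lem:heat}(1). Take $f$ as in
Lemma~\ref{lem:beta}. By Lemma~\ref{lem:heat}(2),
\begin{equation}\label{eq:conjugates}
  \beta(f^x)\leq\eta+2(R+N)\gamma_0\leq2\eta\qquad(x\in B(R+N)).
\end{equation}
By Lemma~\ref{lem:normal}, there are $x_1,x_2\in B(N)$ such that
\[
  h_1=[f^{x_1},h]\neq1\qquad\text{and}\qquad h_2=[h_1,h_1^{x_2}]\neq1 .
\]

Let $x\in B(R-\ell-2N)$. We can write $h_1^x$ in two ways:
\[
  h_1^x=(h^{-1})^{f^{x_1}x}\,h^x=(f^{x_1x})^{-1}\,(f^{x_1x})^{h^x}.
\]
The first is a product of two elements of $\Sigma$. To the second we apply
\eqref{eq:conjugates} and Lemma~\ref{lem:heat}(2). This gives
\[
  \alpha(h_1^x)\leq2\gamma_1,\qquad\beta(h_1^x)\leq4\eta+2\gamma_1\leq5\eta .
\]

Now let $x\in B(R-\ell-3N)$. Then $h_2^x=[a,b]$, where $a=h_1^x$ and
$b=h_1^{x_2x}$ both satisfy the last two estimates. By Lemma~\ref{lem:heat}(3),
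\begin{align*}
  \|h_2^xv-v\|=\|abv-bav\|
  &\leq\|(a-1)(b-1)v\|+\|(b-1)(a-1)v\|\\
  &\leq24\gamma_1(5\eta+2\gamma_1)\leq144\gamma_1\eta .
\end{align*}
Thus every symmetric probability measure $\nu'$ on $\Sigma(h_2,R-\ell-3N)$
satisfies
\[
  2\omega\fl\Delta_{\nu'}v,v\fr\leq144^2\omega\gamma_1^2\eta^2
  =144^2N^{-3}\leq\frac1{10N}.
\]
On the other hand,
$w_0\fl\Delta_{1_S}v,v\fr\leq\lambda(w_01_S+\omega\nu)\leq\theta$. Using $v$ as a
test vector, we conclude that
$\lambda(w_01_S+2\omega\nu')\leq\theta+1/(10N)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ladder}}
Since $L=O(\log\log|G|)$, it suffices to treat a generating set $X$ which
contains a ladder of length $L$. Let $S$ consist of this ladder, a minimal
generating subset of $X$, and the inverses of all these elements. Then
$1\notin S$ and $|S|\leq6N$, as required above. Put
\[
  R_j=(4N-j)(\ell+3N)+N\qquad(0\leq j\leq4N),
\]
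and note that $R_0\leq\ell N^3$. We claim that
\begin{equation}\label{eq:gap}
  \lambda(1_S)>\frac1{20w_0R_0^2}.
\end{equation}

Suppose not, and let $v\in\ell^2_0(G)$ be a unit eigenvector for $\lambda(1_S)$.
Then $\|sv-v\|^2\leq2\lambda(1_S)$ for $s\in S$. Choose any $h\in S$. Every
$\sigma\in\Sigma(h,R_0)$ has length at most $3R_0$, so
$\|\sigma v-v\|^2\leq18R_0^2\lambda(1_S)$. Testing with $v$ shows that
$\mathrm P(h,R_0,w_0,1/2)$ holds.

We now apply Lemma~\ref{lem:doubling} $4N$ times, passing through the radii
$R_j$. The parameter $\theta$ never exceeds $9/10$. We end with an element
$h'\neq1$ for which $\mathrm P(h',N,2^{4N}w_0,9/10)$ holds.

By Lemma~\ref{lem:normal}, the set $\Sigma=\Sigma(h',N)$ generates $G$. Let $\nu$
be the uniform measure on $\Sigma$, and let $u\in\ell^2_0(G)$ be any unit vector.
The average of $\|gu-u\|^2$ over $G$ is $2$, and each $g\in G$ is a product of at
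most $|G|$ elements of $\Sigma$. So $\|\sigma u-u\|\geq1/|G|$ for some
$\sigma\in\Sigma$, and hence $\lambda(\nu)\geq1/(2|G|^3)\geq2^{-3N-1}$. This
gives
\[
  \frac9{10}\geq2^{4N}w_0\lambda(\nu)\geq2^{N-1},
\]
a contradiction. So \eqref{eq:gap} holds, and $\lambda(1_S)\geq N^{-O(1)}$.

Finally, the lazy random walk $1-\Delta_{1_S}/(2|S|)$ has norm at most
$1-\lambda(1_S)/(12N)$ on $\ell^2_0(G)$. After
$t=\lceil12N^2/\lambda(1_S)\rceil$ steps, the probability of each element of $G$
differs from $1/|G|$ by at most $e^{-N}<1/|G|$, so it is positive. Therefore
\[
  \diam(\Cay(G,X))\leq\diam(\Cay(G,S))\leq t\leq N^{O(1)} .
\]
This proves Theorem~\ref{thm:ladder}, and with it Theorem~\ref{thm:main}.\qed

\begin{thebibliography}{99}

\bibitem{BBS} L.~Babai, R.~Beals and \'A.~Seress, \emph{On the diameter of the
symmetric group: polynomial bounds}, Proc. 15th ACM--SIAM Symposium on Discrete
Algorithms (2004), 1108--1112.

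\bibitem{BS} L.~Babai and \'A.~Seress, \emph{On the diameter of permutation
groups}, European J. Combin. \textbf{13} (1992), 231--243.

\bibitem{BDH} J.~Bajpai, D.~Dona and H.~A.~Helfgott, \emph{Growth estimates and
diameter bounds for untwisted classical groups}, arXiv:2110.02942.

\bibitem{BGHHSS} J.~Bamberg, N.~Gill, T.~Hayes, H.~A.~Helfgott, \'A.~Seress and
P.~Spiga, \emph{Bounds on the diameter of Cayley graphs of the symmetric group},
J. Algebraic Combin. \textbf{40} (2014), 1--22.

\bibitem{BGT} E.~Breuillard, B.~Green and T.~Tao, \emph{Approximate subgroups of
linear groups}, Geom. Funct. Anal. \textbf{21} (2011), 774--819.

\bibitem{Eberhard} S.~Eberhard, \emph{Diameter of classical groups generated by
transvections}, arXiv:2308.07086.

\bibitem{EJ} S.~Eberhard and U.~Jezernik, \emph{Babai's conjecture for high-rank
classical groups with random generators}, Invent. Math. \textbf{227} (2022),
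149--210.

\bibitem{EMST} S.~Eberhard, E.~Maini, L.~Sabatini and G.~Tracey, \emph{Diameter
bounds for arbitrary finite groups and applications}, arXiv:2604.15303.

\bibitem{GHS} M.~Garonzi, Z.~Halasi and G.~Somlai, \emph{On the diameter of
Cayley graphs of classical groups with generating sets containing a
transvection}, arXiv:2203.03323.

\bibitem{Halasi} Z.~Halasi, \emph{Diameter of Cayley graphs of $\SL(n,p)$ with
generating sets containing a transvection}, J. Algebra \textbf{569} (2021),
195--219.

\bibitem{HMPQ} Z.~Halasi, A.~Mar\'oti, L.~Pyber and Y.~Qiao, \emph{An improved
diameter bound for finite simple groups of Lie type}, Bull. Lond. Math. Soc.
\textbf{51} (2019), 645--657.

\bibitem{Helfgott} H.~A.~Helfgott, \emph{Growth and generation in
$\SL_2(\mathbb Z/p\mathbb Z)$}, Ann. of Math. \textbf{167} (2008), 601--623.

\bibitem{HS} H.~A.~Helfgott and \'A.~Seress, \emph{On the diameter of permutation
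groups}, Ann. of Math. \textbf{179} (2014), 611--658.

\bibitem{LP} M.~J.~Larsen and R.~Pink, \emph{Finite subgroups of algebraic
groups}, J. Amer. Math. Soc. \textbf{24} (2011), 1105--1158.

\bibitem{LS} M.~W.~Liebeck and J.~Saxl, \emph{Minimal degrees of primitive
permutation groups, with an application to monodromy groups of covers of Riemann
surfaces}, Proc. London Math. Soc. (3) \textbf{63} (1991), 266--314.

\bibitem{Nash} J.~Nash, \emph{Non-cooperative games}, Ann. of Math. \textbf{54}
(1951), 286--295.

\bibitem{Nayak} A.~Nayak, \emph{Optimal lower bounds for quantum automata and
random access codes}, Proc. 40th IEEE Symposium on Foundations of Computer
Science (1999), 369--376.

\bibitem{Ozawa} N.~Ozawa, \emph{A functional analysis proof of Gromov's
polynomial growth theorem}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{51}
(2018), 549--556.

\bibitem{PS} L.~Pyber and E.~Szab\'o, \emph{Growth in finite simple groups of Lie
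type}, J. Amer. Math. Soc. \textbf{29} (2016), 95--146.

\bibitem{Tao} T.~Tao, \emph{Hilbert's fifth problem and related topics}, Graduate
Studies in Mathematics 153, American Mathematical Society, 2014.

\bibitem{Watrous} J.~Watrous, \emph{The theory of quantum information}, Cambridge
University Press, 2018.

\end{thebibliography}

\end{document}
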